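\documentclass[11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\bk}{\mathbf k}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GL}{\mathrm{GL}}
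\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Gaussian moments of cusp forms over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For individual cusp forms on $\PGL_2$ over $\F_q(t)$, with $q$ fixed, we obtain the Gaussian moments predicted by Berry's random wave conjecture, up to any prescribed order and with a power saving.
The forms are the non-dihedral newforms of level $P^{2j}$ that belong to the principal series at the prime $P$. The exponent $j$ is large in terms of the order, the characteristic is large in terms of $j$, and the degree of $P$ tends to infinity.
Consequently, the value distribution of each such form is close to the normal distribution.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Prior work over $\mathbb Q$}

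\subsubsection{The random wave conjecture}

\cite{Berry} proposed that a highly excited eigenfunction of a chaotic system looks like a superposition of plane waves with random phases, and \cite{HR} tested this numerically for Maass forms. A standard formulation, as in \cite[Conjecture 1.1]{Hum}, involves the moments $m_k$ of a standard Gaussian, so that $m_k = 1 \cdot 3 \cdots (k-1)$ for even $k$ and $m_k = 0$ for odd $k$.

\begin{conj} \label{RWC}
Fix $k \geq 1$ and a compact subset $\Omega$ of $\mathrm{SL}_2(\mathbb Z) \backslash \mathbb H$ of positive area whose boundary has area zero. For real Hecke--Maass cusp forms $\phi$ of mean square $1$, with eigenvalue tending to infinity, we have
\[
\frac{1}{\operatorname{vol}(\Omega)} \int_\Omega \phi^k \to m_k.
\]
\end{conj}

\subsubsection{Moments of order at most four}

The case $k=2$ is arithmetic quantum unique ergodicity, proved in \cite{Lin, Sound}. The case $k=3$ was treated in \cite{Watson} for the whole surface, and in \cite{Huang} with compactly supported weights.
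For $k=4$, \cite{BK17} obtained the asymptotic on the whole surface under the Generalized Lindel\"of Hypothesis, \cite{HK} obtained it unconditionally for dihedral forms, and \cite{Ki} gave an essentially sharp upper bound. An unconditional proof of the case $k=4$ has recently been announced in \cite{Zhu}.

Triple product formulas express these low moments through central values of $L$-functions. Such an expression is not available for $k \geq 5$, and we know of no result in the literature that gives the conjectured moments of individual cusp forms in this range, even under the Generalized Riemann Hypothesis.

\subsubsection{The level aspect}

One can let the level grow in place of the eigenvalue. Here mass equidistribution was established in \cite{NPS}, and fourth moments were bounded in \cite{BK15}. The closest counterpart of a Maass form of large eigenvalue is a newform whose component at some prime is a highly ramified principal series representation. This analogy is developed in \cite{Nelson} and \cite{AT}, where such forms are studied by means of microlocalized vectors.

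\subsection{Our results over function fields}

Let $q$ be a power of a prime $p$, put $F = \F_q(t)$, and write $|f| = q^{\deg f}$ for $f \in \F_q[t]$. In this setting Hecke eigenvalues are traces of Frobenius on a sheaf, which \cite{Sawin} used to bound the sup-norm of newforms of squarefree level.

\subsubsection{Moments of newforms}

Let $\cX = \PGL_2(F) \backslash \PGL_2(\A_F)$, with its invariant probability measure $\mu$. Denote by $g_l$ the element $\diag(t^l,1)$ at the place $\infty$. Then $\cX$ is the disjoint union of the compact open sets
\[
\cX_l = \PGL_2(F) \, g_l \prod_v \PGL_2(\cO_v), \qquad l \geq 0.
\]
The index $l$ is the height in the cusp, and $\mu(\cX_l) \ll_q q^{-l}$.

Let $P \in \F_q[t]$ be monic and irreducible. Let $\pi$ be a non-dihedral cuspidal automorphic representation of $\PGL_2(\A_F)$, unramified at all places other than $P$ (including $\infty$), such that $\pi_P$ is induced from $(\chi, \chi^{-1})$ for a character $\chi$ of conductor $P^j$. The conductor of $\pi$ is then $P^{2j}$. As in \cite{Nelson}, we translate its newform by a diagonal matrix at $P$ so that it becomes invariant under the matrices in $\GL_2(\cO_P)$ that are diagonal modulo $P^j$. By multiplicity one we can take the resulting function $\phi$ to be real, and we normalize it by $\int \phi^2 d\mu = 1$. We call $\phi$ a \emph{principal newform of level $P^{2j}$}.

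\begin{thm} \label{Main}
For every $K \geq 1$ there exists $j_0$, and for every $j \geq j_0$ there exist $p_0$ and $\delta > 0$, such that the following holds when $p \geq p_0$. For every principal newform $\phi$ of level $P^{2j}$, every $1 \leq k \leq K$, and every $l \geq 0$ we have
\[
\frac{1}{\mu(\cX_l)} \int_{\cX_l} \phi^k \, d\mu = m_k + O\left( |P|^{-\delta} \right)
\]
with an implied constant depending only on $q$, $j$, $K$ and $l$.
\end{thm}

There is no averaging over $\phi$, and $q$ stays fixed as $|P| \to \infty$. For instance, $q$ can be any large enough prime. Some hypothesis on dihedral forms is needed, since a form induced from $\F_{q^2}(t)$ vanishes on every other $\cX_l$.

The theorem does not cover all newforms. For given $j$ and $q$ we obtain finitely many moments, and we say nothing about squarefree levels, about supercuspidal $\pi_P$, or about $j \to \infty$ with $P$ fixed.

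\subsubsection{Value distribution}

The next statement concerns all of $\cX$, so it applies equally to the untranslated newform.

\begin{cor} \label{Dist}
For every $\epsilon > 0$ there exists $j_0$, and for every $j \geq j_0$ there exists $p_0$, such that if $p \geq p_0$ and $\deg P$ is large enough in terms of $q$, $j$ and $\epsilon$, then every principal newform $\phi$ of level $P^{2j}$ satisfies
\[
\sup_{x \in \mathbb R} \left| \mu \{ \phi \leq x \} - \frac{1}{\sqrt{2\pi}} \int_{-\infty}^x \exp(-v^2/2) \, dv \right| < \epsilon.
\]
\end{cor}

\subsubsection{Strategy of the proof of Theorem \ref{Main}}

We split $\phi$ into $|P|-1$ wave packets $\phi_u$, each oscillating in its own direction. The main point is that a product of packets with distinct directions has a very small average. Newton's identities then show that $\phi$ has the moments of a Gaussian whose variance is the square function $\sum_u |\phi_u|^2$, and it remains to prove that this function is nearly constant.

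The average of a product of packets is a sum of a trace function over an affine space, and we need nearly square-root cancellation in it. As in \cite{SS22}, Artin's affine theorem reduces this to a study of the sheaf at infinity. \cite{SS25} uses the effect of translations on a sheaf near infinity, which is governed by its slopes, to confine the obstruction to vanishing of cohomology to a set of small dimension. We use translations for the same purpose. Our sheaf has slope $j-1$ at the roots of $P$, and we translate the zeros of a polynomial that approach these roots by amounts matched to this slope. This multiplies the sheaf by an Artin--Schreier sheaf. As in \cite{ST}, a point at infinity contributes nothing unless that Artin--Schreier sheaf is trivial.

The remaining points are described, at each root of $P$, by a system of equations whose size does not depend on $P$. Its solutions are $k$-tuples of polynomial curves on a quadric surface that have high contact with a common family of conics and sum to zero. In Section \ref{PolygonSection} we show that the last condition lowers the dimension by as much as we like once $j$ is large. This saving is collected at all $\deg P$ roots.

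The same method bounds the square function, and gives cancellation in sums of Hecke eigenvalues over short progressions, from which its concentration follows.

\section{Wave Packets} \label{PacketSection}

Fix $K$, assume that $p > j \geq 4$, and put
\[
T = \deg P, \quad Q = q^T, \quad d = j-1, \quad R = \F_q[t]/(P^j), \quad \kappa = \F_q[t]/(P).
\]
We also fix $l \geq -1$ and set $n = jT-2-l$. We may assume that $T$ is large in terms of $q,j,K,l$, because only finitely many forms are thereby omitted. The notation $X \lesssim Y$ means $|X| \leq C' C^T Y$, where $C$ depends only on $j$ and $K$, while $C'$ may also depend on $q$ and $l$. Since $C^T = Q^{\log_q C}$, this factor is an arbitrarily small power of $Q$ when $q$ is large. Constants implied by $\ll$ and $O(1)$ depend only on $j$ and $K$.

The letter $\tau$ denotes a root of $P$ in $\Fb$. For a nontrivial additive character $\psi$ of $\F_q$ we put
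\[
e(x) = \psi \Big( \sum_\tau \Res_\tau \frac{x \, dt}{P^j} \Big), \qquad x \in R.
\]
As $p > j$ and $\chi$ has conductor $P^j$, there is $c \in R^\times$ with $\chi(x) = e(c \log x)$ for $x \equiv 1 \bmod P$.

By the Langlands correspondence, due to Drinfeld in rank two (see \cite{Laf}), $\pi$ gives rise to a lisse $\ell$-adic sheaf $\cE$ of rank $2$ on $\PP^1 \setminus \{P = 0\}$, pure of weight $0$ and with trivial determinant, on which inertia at $P$ acts by $\chi \oplus \chi^{-1}$. It is geometrically irreducible because $\pi$ is not dihedral. Write $L(z,\cE) = \sum_D \lambda(D) z^{\deg D}$. We identify the space $V_n$ of polynomials of degree at most $n$ with $H^0(\PP^1, \cO(n))$, so that a nonzero $f \in V_n$ has a divisor $D$ of degree $n$, and we put $\lambda(f) = \lambda(D)$ and $\lambda(0) = 0$. Thus $\lambda(f)$ is real, vanishes if $P \mid f$, and satisfies $|\lambda(f)| \leq 2^n$. We put $\sigma_m^2 = q^{-m} \sum_{f \in V_m} \lambda(f)^2$, which is zero for $m<0$.

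\begin{lem} \label{RH}
\begin{enumerate}
\item There exists $\sigma > 0$ with $\sigma^{\pm 1} \lesssim 1$ such that $\sigma_m^2 - \sigma^2 \lesssim q^{-m/2}$ uniformly in $m \geq 0$.
\item Let $M$ be an effective divisor on $\PP^1$ of degree less than $T$, and let $\omega$ be a character of $R^\times$. The sum of $\lambda(f)\omega(f)$ over the $f \in V_n$ with a given restriction to $M$ is $\lesssim q^{n/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
With the Euler factor at $P$ omitted from the $L$-function, we have
\[
\sum_D \lambda(D)^2 z^{\deg D} = \frac{(1+z)(1-qz^2)}{(1+z^T)(1-qz)} L(z, \operatorname{Sym}^2 \cE).
\]
By geometric irreducibility, the Grothendieck--Ogg--Shafarevich formula, and \cite{Weil2}, this $L$-function is a polynomial of degree $O(T)$ whose inverse roots have absolute value at most $q^{1/2}$. Moving a contour to $|z| = q^{-1/2}$, past the pole at $q^{-1}$, gives (1).

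For (2), write the divisor of $f$ as $D_1 + D_2$ with $D_1$ supported on $M$ and $D_2$ disjoint from $M$. There are $\lesssim 1$ choices of $D_1$. For each of them, the condition on $f$ is detected by an average of ray class characters of $D_2$. Each resulting sum is at most $q$ times a coefficient, of index at most $n$, of the $L$-function of a rank one twist of $\cE$ with the Euler factors at $M$ and $P$ removed. This is again a polynomial of the above kind.
\end{proof}

In the induced model of $\pi_P$, the form $\phi$ corresponds to the function on $\GL_2(\cO_P)$ that sends a matrix $g$ with bottom row $(r_1,r_2)$ to $\chi(\det g/r_1r_2)$ if $r_1r_2$ is a unit, and to $0$ otherwise. For $u \in \PP^1(\kappa) \setminus \{\pm 1\}$, let $\phi_u \in \pi$ be the form obtained by restricting this function to the set where
\[
r_1/r_2 \equiv \varrho(u) \bmod P, \qquad \varrho(u) = \frac{u+1}{u-1} \in \kappa^\times.
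\]
These $Q-1$ forms are orthogonal, are permuted transitively by the diagonal matrices in $\GL_2(\cO_P)$, and sum to $\phi$. The matrix $1 + P^d \smat{0}{x}{0}{0}$ multiplies $\phi_u$ by $e(-cP^d x \varrho(u))$. These characters are distinct, $\varrho(1/u) = -\varrho(u)$, and $\phi$ is real, so
\begin{equation} \label{Conj}
\overline{\phi_u} = \phi_{1/u}.
\end{equation}

For $y \in R^\times$ and $\alpha \in R$, we place $\bk(y,\alpha) = \smat{y}{-\alpha}{0}{1}\smat{1}{-1}{1}{1}$ at $P$ and write $\phi_u(y,\alpha) = \phi_u(g_l \bk(y,\alpha))$. These matrices represent, once each, those cosets of the diagonal subgroup in $\GL_2(R)$ whose bottom entries are both units. Such cosets make up a proportion $1 - 2/(Q+1)$ of all cosets. We denote by $\E$ the average over $(y,\alpha)$. Until the end of the proof of Theorem \ref{Main}, we replace the normalization of $\phi$ by the one in the next lemma.

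\begin{lem} \label{Whittaker}
After multiplying $\phi$ by a positive constant, there is $\varepsilon$ with $|\varepsilon| = 1$ such that for $u \neq 0, \infty$,
\begin{equation} \label{Expansion}
\phi_u(y,\alpha) = \varepsilon q^{-n/2} \sum_{f \in V_n} \lambda(f) W_u(yf) e(-\alpha f), \quad
W_u(w) = Q^{-j/2} \sum_{\substack{v \in R \\ v \equiv u \bmod P}} \overline{\chi}\big(w(v^2-1)\big) e(-vw).
\end{equation}
Moreover, $\E |\phi_u|^2 \lesssim Q^{-1}$ for every $u$, and $\int \phi^2 d\mu - \sigma^2 \lesssim Q^{-1}$.
\end{lem}

\begin{proof}
We use the Whittaker expansion $\sum_{\gamma \in F^\times} W(\diag(\gamma,1)g)$ for the additive character $\prod_v \psi_v$ attached to $\psi$ and $dt$. Only $\gamma = f/P^j$ with $f \in V_n$ contribute. If $f = P^m f_1$ with $P \nmid f_1$, the places other than $P$ contribute $q^{-(n-mT)/2}\lambda(f_1)$, where $f_1$ is viewed in $V_{n-mT}$.

At $P$, the Jacquet integral of a vector $\Phi$ in the induced model, evaluated at $\diag(\gamma,1)\bk$, is
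\[
\chi^{-1}(\gamma) |\gamma|_P^{1/2} \int_{F_P} \Phi \left( \smat{0}{-1}{1}{x} \bk \right) \psi_P(-\gamma x) \, dx.
\]
For $\bk = \bk(y,\alpha)$ and $x = \alpha + yv$, the matrix in the integrand has determinant $2y$ and bottom row $y(v+1,v-1)$. For the vector defining $\phi_u$, its value is thus $\chi(2)\overline{\chi}(y(v^2-1))$ if $v \equiv u \bmod P$, and zero otherwise. Shifting $v$ by multiples of $P^d$ shows that the integral vanishes unless $yf \equiv 2cu/(1-u^2) \bmod P$. In particular $P \nmid f$, and \eqref{Expansion} follows.

By Parseval's identity, $|W_u|^2$ has mean $1/(Q-1)$ on $R^\times$. So in the invariant norm of the Kirillov model, each $\phi_u$ has local norm $(Q-1)^{-1/2}$, and $\phi$ has local norm $1$. Apply Parseval's identity in $\alpha$ to the expansion at $g_l \smat{y}{-\alpha}{0}{1}\bk$, for any fixed $\bk \in \GL_2(\cO_P)$, and average over $y$. We get a mean square of the form $\sum_{m \geq 0} \beta_m \sigma^2_{n-mT}$, where the $\beta_m \geq 0$ sum to the square of the local norm. This bounds $\E|\phi_u|^2$.

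For $\phi$ and $\bk = \smat{1}{-1}{1}{1}$, all packets but two are supported on $m=0$, so $\beta_0 \geq 1 - 2/(Q-1)$. Hence the mean of $\phi^2$ on $\cX_l$ differs from $\sigma_n^2$ by $\lesssim Q^{-1}$, uniformly in $l$. We sum over $l$ using Lemma \ref{RH}(1).
\end{proof}

The direction of $\phi_u$ is a point on the hyperbola $a^2 - b^2 = 1$, namely
\[
a(u) = \frac{1+u^2}{1-u^2}, \qquad b(u) = \frac{2u}{1-u^2}.
\]
Replacing $u$ by $1/u$ negates both coordinates, and replacing $u$ by $-u$ negates $b$ alone.

\begin{lem} \label{Phase}
Let $u \in \kappa$ satisfy $u(u^4-1) \neq 0$, and put $a = a(u)$, $b = b(u)$. Then $W_u$ is supported on $w \equiv cb \bmod P$. There it equals $\varepsilon_u e(\Psi_u(w))$, where $|\varepsilon_u| = 1$ and $\Psi_u$ is a polynomial over $R$ satisfying
\[
w\Psi_u' \equiv -ca, \qquad (w\Psi_u')' \equiv -\frac{b}{a}, \qquad (w\Psi_u')'' \equiv -\frac{1}{ca^3}, \qquad w^2\Psi_u'' \equiv \frac{c}{a} \mod P.
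\]
\end{lem}

\begin{proof}
Up to a constant, the phase in $W_u$ is $-c\log w - c\log(v^2-1) - vw$. It is critical in $v$ when $w = cb(v)$, and its second derivative in $v$ is the unit $2c(v^2+1)/(v^2-1)^2$. By Hensel's lemma, a change of variable turns the phase into its critical value plus $\rho x^2$ with $x \in PR$, where $\rho$ is a unit depending only on $u$. The Gauss sum over $x$ has absolute value $Q^{j/2}$.

Let $\Psi_u$ be the Taylor polynomial of degree $j$ of the critical value. The derivative of the critical value, multiplied by $w$, is $-c - vw = -ca(v) = -c\sqrt{1+w^2/c^2}$. The congruences follow by differentiation.
\end{proof}

\section{Polynomial Curves on a Quadric} \label{PolygonSection}

In this section we work over $\C$, with polynomials in a variable $s$. For $u$ with $u(u^4-1) \neq 0$, let $\Theta_u$ be the affine variety of pairs $\theta = (f,A)$ of polynomials of degree at most $d$ such that
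\[
f(0) = b(u), \qquad A(0) = a(u), \qquad f \mid A^2-1.
\]
The coefficients of $B = (A^2-1)/f$ are regular functions on $\Theta_u$, so $\theta$ is a curve on the quadric $A^2 - fB = 1$. Its contact with the hyperbola is measured by
\[
N_0(\theta) = A^2 - f^2 - 1.
\]
If $N_0(\theta) = 0$ then $A \pm f$ are units, so $\theta$ is constant. For nonconstant $\theta$, let $\operatorname{cusp}(\theta)$ be the number of nonzero roots of $\gcd(f',A',B')$, counted with multiplicity.

For a first-order deformation $\dot\theta = (\dot f, \dot A, \dot B)$ of $\theta$ on the quadric, we put
\[
J(\dot\theta) = \frac{\dot f A' - \dot A f'}{f} = \frac{\dot f B' - \dot B f'}{2A}.
\]
Since $f$ and $A$ are coprime, this is a polynomial divisible by $\gcd(f',A',B')$. We also have
\begin{equation} \label{Jid}
2f^2 J(\dot\theta) = \dot A N_0' - A' \dot N_0.
\end{equation}

\begin{lem} \label{Contact}
For all but finitely many $u$, every nonconstant $\theta \in \Theta_u$ satisfies
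\[
\ord_{s=0} N_0(\theta) + \operatorname{cusp}(\theta) \leq \deg A.
\]
In particular, $N_0(\theta) \equiv 0 \bmod s^{d+1}$ only for constant $\theta$.
\end{lem}

\begin{proof}
Otherwise there is an irreducible curve of counterexamples on which $u$ is not constant. Take its generic point, and let a dot denote $d/du$. We have $\deg \dot f \leq \deg f$ and $\deg \dot A \leq \deg A$, so $\deg J(\dot\theta) \leq \deg A - 1$. By \eqref{Jid}, the order of $J(\dot\theta)$ at $0$ is at least $\ord N_0 - 1$. Thus $J(\dot\theta)$ has more zeros than its degree allows, and so it vanishes.

This says that the Jacobian of $(f,A)$ with respect to $(u,s)$ is zero, so $f$ and $A$ satisfy an irreducible polynomial relation over $\C$. Putting $s=0$, we see that the relation is the equation of the hyperbola. Then $N_0(\theta) = 0$, a contradiction.
\end{proof}

The exceptional set is defined over $\mathbb Q$. We fix a nonzero $\Delta \in \mathbb Z[u]$, depending on $d$ and divisible by $u(u^4-1)$, that vanishes on it and whose nonzero roots are stable under $u \mapsto -u$ and $u \mapsto 1/u$.

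Next we move the hyperbola. Put
\[
N(\theta; y,\alpha) = (A - \alpha f)^2 - y^2f^2 - 1.
\]
Given $u_1, \dots, u_k$, let $Z = Z(u_1, \dots, u_k)$ be the variety of tuples $(y,\alpha,\theta_1,\dots,\theta_k)$, with $\theta_r \in \Theta_{u_r}$ and $y, \alpha \in \C[s]/(s^d)$, such that $y(0) = 1$, $\alpha(0) = 0$, and
\begin{equation} \label{System}
N(\theta_r; y,\alpha) \equiv 0 \quad (1 \leq r \leq k), \qquad \sum_{r=1}^k f_r \equiv \sum_{r=1}^k A_r \equiv 0 \mod s^d.
\end{equation}

\begin{thm} \label{Polygon}
Let $k, C \geq 1$ be integers, and let $d$ be large enough in terms of $k$ and $C$. If $\Delta(u_r) \neq 0$ for all $r$, and the numbers $b(u_r)^2$ are distinct, then $\dim Z < 2d - C$.
\end{thm}

\begin{proof}
Suppose that $Z_0$ is a reduced irreducible component of dimension at least $2d-C$. Rescaling $s$ makes $Z_0$ a weighted cone whose vertex is the constant solution. So setting a coefficient of a positive power of $s$ equal to zero lowers the dimension by at most $1$.

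By Lemma \ref{Contact}, the $k$ coefficients of $s^d$ in the $N_0(\theta_r)$ cut the fiber of $Z_0$ over $(y,\alpha) = (1,0)$ down to the vertex. By semicontinuity and rescaling, all fibers of $Z_0$ over the $(y,\alpha)$-space then have dimension at most $k$.

Let $\eta_r(y,\alpha) = N(\theta_r(0); y,\alpha)$. Its gradient at $(1,0)$ is $-2b(u_r)(b(u_r), a(u_r))$. Hence $\eta_r$ and $\alpha$ are local coordinates on the plane at $(1,0)$, and so are any two of the $\eta_r$.

\emph{Step 1: a point at which exactly one curve is constant.}
Put $g = C+k$. Impose $(y,\alpha) \equiv (1,0) \bmod s^{d-g}$, which is $2(d-g-1)$ equations. Then $N_0(\theta_r) \equiv 0 \bmod s^{d-g}$ for every $r$, so by Lemma \ref{Contact} another $g+1$ equations force $\theta_1$ to be constant. What is left has dimension at least $g+1-C > k$, so it contains a point $x$ with $(y,\alpha) \neq (1,0)$. At $x$ we have $\eta_1 \equiv 0$. It follows that $\eta_r \not\equiv 0$, and so $\theta_r$ is not constant, for every $r \geq 2$.

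\emph{Step 2: the tangent space at $x$.}
We claim that the Zariski tangent vectors to $Z_0$ at $x$ with $\dot y = \dot\alpha = 0$ form a space of dimension at most $C_1 = k(6g+3)$.

Fix $r \geq 2$ and let $\theta = (f,A)$ be the value of $\theta_r$ at $x$. Lemma \ref{Contact} gives
\[
d-g \leq \ord N_0(\theta) \leq \deg A \leq d, \qquad \operatorname{cusp}(\theta) \leq g.
\]
Under a small perturbation of $\theta$ in $\Theta_{u_r}$, the polynomial $A^2-1$ acquires at most $2g$ new roots near infinity, and hence so does its divisor $f$. Therefore $\deg f_r \leq \deg f + 2g$ near $x$, and thus on all of $Z_0$. So a tangent vector has $\deg \dot f \leq \deg f + 2g$, which gives $\deg J(\dot\theta) \leq d+2g-1$.

If $\dot y = \dot \alpha = 0$, then $\dot N_0 \equiv 0 \bmod s^{d-g}$, so $s^{d-g-1}$ divides $J(\dot\theta)$ by \eqref{Jid}. Thus $J(\dot\theta)$ lies in a space of dimension $3g+1$. If it vanishes, then $\dot\theta = \xi \cdot (f',A',B')$ for some $\xi \in \C(s)$. The function $\xi$ has at most $g$ poles in $\C^\times$. Its pole at $0$ has order at most $g$, because $\dot N_0 = \xi N_0'$. Its pole at $\infty$ has order at most $g+1$, because $\dot A = \xi A'$. So $\xi$ lies in a space of dimension at most $3g+2$.

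Finally, by \eqref{System}, the vectors $\dot\theta_2, \dots, \dot\theta_k$ determine $\dot\theta_1$ up to two coefficients. The claim follows.

\emph{Step 3: every curve is nearly a line.}
By Step 2, the germ of $Z_0$ at $x$ is embedded by the coefficients of $\eta = \eta_1$, those of $\alpha$, and $C_1$ further functions. Put $g_1 = g+C+C_1$ and assume that $d > 3g_1$. Freeze $\alpha$ and the further functions at their values at $x$, and require $\eta$ to involve only the powers $s^m$ with $d-g_1 \leq m \leq d-g$. These are $2d - 3 - (g_1-g) + C_1$ equations, so they define a germ of positive dimension.

Take a sequence of points other than $x$ in this germ, tending to $x$. All coordinates differ from those of $x$ by at most a constant times $\|\eta\|$, the largest absolute value of a coefficient of $\eta$. In particular this holds for the coefficients $(f_{1,m}, A_{1,m})$ of $s^m$ in $\theta_1$, for $m \geq 1$. Since $(y,\alpha) \equiv (1,0) \bmod s^{d-g}$ at $x$, the coefficient of $s^m$ in $N(\theta_1;y,\alpha)$ gives
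\[
[s^m]\eta + 2a(u_1)A_{1,m} - 2b(u_1)f_{1,m} = o(\|\eta\|), \qquad 1 \leq m \leq d-g.
\]
So along a subsequence, a coefficient of $\theta_1$ of some index $m_0 \geq d-g_1$ is comparable to $\|\eta\|$.

Now replace $s$ by $\rho s$, with $\rho > 0$ chosen so that the largest coefficient of positive index in $\theta_1$ has absolute value $1$. Then $\rho \to \infty$, and a coefficient of index $0 < m < d-g_1$ is at most a constant times $\rho^{m-m_0}$. A subsequence therefore converges to a nonconstant point
\[
f^* = b + s^{d-g_1}\varphi, \qquad A^* = a + s^{d-g_1}\beta, \qquad \deg \varphi, \deg \beta \leq g_1
\]
in the closure of the image of $Z_0$ in $\Theta_{u_1}$, where $(a,b) = (a(u_1),b(u_1))$.

If $\varphi = 0$, then $\deg A^* \geq d-g_1$. As in Step 2, all nearby points of $\Theta_{u_1}$ satisfy
\begin{equation} \label{TypeOne}
\deg f \leq 2g_1.
\end{equation}
If $\varphi \neq 0$, then $\varphi A^* \equiv a\varphi - b\beta \bmod f^*$, so $f^*$ divides $(a\varphi-b\beta)^2 - \varphi^2$. The latter has degree less than $\deg f^*$, so it vanishes. Thus, for one choice of sign, $A^* \mp 1$ is a constant multiple of $f^*$. For a nearby point, the factor of $f$ whose roots are near those of $f^*$ is coprime to $A \pm 1$, so it divides $A \mp 1$. Hence
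\begin{equation} \label{TypeTwo}
(A \mp 1)/f \text{ is a ratio of polynomials of degree at most } g_1.
\end{equation}
Conditions \eqref{TypeOne} and \eqref{TypeTwo} are Zariski closed. One of them holds for $\theta_1$ on a nonempty Euclidean open subset of $Z_0$, so it holds on all of $Z_0$. By symmetry, the same is true for each $\theta_r$.

\emph{Step 4: lines.}
By imposing at most $2g_1$ equations for each $r$, we make $f_r$ constant in case \eqref{TypeOne}, and $(A_r \mp 1)/f_r$ constant in case \eqref{TypeTwo}. The resulting cone $Z_1$ has dimension at least $2d-C-2kg_1$. In the second case the constant is $x_r = u_r^{\pm 1}$, and \eqref{System} gives
\[
f_r \equiv \frac{\mp 2(x_r - \alpha)}{(x_r-\alpha)^2 - y^2} \mod s^d.
\]
The $x_r$ are distinct, so these rational functions of $(y,\alpha)$ have distinct polar lines. Thus if the second case occurs at all, $\sum_r f_r$ is a nonzero rational function of $(y,\alpha)$.

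If only the first case occurs, then \eqref{System} gives $\sum_r \sqrt{1+b(u_r)^2y^2} \equiv 0$ for suitable branches. These square roots have distinct branch points, so the product of this sum over all choices of signs is a nonzero polynomial in $y$.

Either way, there is a nonzero polynomial $\Pi$ of degree at most $2^k$ with $\Pi(y,\alpha) \equiv 0 \bmod s^d$ on $Z_1$. Choose a line through $(1,0)$ on which $\Pi$ is not identically zero. Among the $(y,\alpha)$ that lie on this line, the congruence has codimension at least $d/2^k - 1$. Every component of its solution set is a cone containing the vertex, so the codimension in the whole $(y,\alpha)$-space is at least as large. Hence $\dim Z_1 \leq 2d + k - d/2^k$, a contradiction for large $d$.
\end{proof}

We choose $j_0$ so that Theorem \ref{Polygon} applies for $j \geq j_0$, every $k \leq 2K$, and $C = k+4$. For fixed $j$, this conclusion and the last sentence of Lemma \ref{Contact} are first-order statements about an algebraically closed field. They therefore hold over $\Fb$ once $p$ is large in terms of $j$ and $K$, which we assume from now on. We put
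\[
\cU = \{u \in \kappa : \Delta(u) \neq 0\}.
\]

\section{Sums of Betti Numbers}

We extend $\cE$ by zero to $\PP^1$. Its $n$th symmetric power $\cE^{(n)}$ is a sheaf on $\operatorname{Sym}^n \PP^1$, punctually pure of weight $0$, with trace function $\lambda$. We write $\cE^{(n)}(f)$ for its pullback along the map taking $f$ to its divisor. Three standard properties of symmetric powers of sheaves will be used.

\begin{itemize}
\item On sums of two disjoint divisors, the symmetric power is the tensor product of the symmetric powers on the summands.
\item The sheaf $(\mathcal A \oplus \mathcal B)^{(m)}$ is the direct sum of the pushforwards of $\mathcal A^{(i)} \boxtimes \mathcal B^{(m-i)}$ under addition of divisors.
\item The restriction of $\mathcal A^{(m)}$ to the strict henselization at $D$ depends only on the restrictions of $\mathcal A$ to the strict henselizations at the points of $D$.
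\end{itemize}

We view $R$ as the set of $\F_q$-points of an affine space, whose $\Fb$-points are jets of order $d$ at all the $\tau$. The function $\chi(\varphi)$ on $R^\times$ is the trace function of a rank one sheaf, given over $\Fb$ by
\[
\cL_\chi(\varphi) = \bigotimes_\tau \mathcal M_\tau(\varphi), \qquad
\mathcal M_\tau(\varphi) = \cK_\tau(\varphi(\tau)) \otimes \cL_\psi \Big( \Res_\tau \frac{c \log(\varphi/\varphi(\tau)) \, dt}{P^j} \Big),
\]
where the $\cK_\tau$ are Kummer sheaves and $\cL_\psi$ is the Artin--Schreier sheaf. By class field theory, on the punctured strict henselization of the $x$-line at $\tau$ we have
\begin{equation} \label{LocalE}
\cE \cong \mathcal M_\tau(t-x) \oplus \mathcal M_\tau(t-x)^{-1}.
\end{equation}

We need Betti number bounds that are exponential in the number of variables. We adapt the method of \cite{KatzBetti}, which bounds Betti numbers by Euler characteristics of linear sections.

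\begin{prop} \label{Betti}
Let $Y \subseteq \A^N_{\Fb}$, with $N \leq CT$, be defined by at most $CT$ equations of degree at most $C$. Let $f_1, \dots, f_k \colon Y \to V_n \setminus \{0\}$ and $\Phi \colon Y \to \A^1$ be given by polynomials of degree at most $C$, and let $\cK$ be a rank one lisse sheaf on $Y$ of finite order prime to $p$. Then
\[
\sum_i \dim H^i_c \Big( Y, \cK \otimes \cL_\psi(\Phi) \otimes \bigotimes_{r=1}^k \cE^{(n)}(f_r) \Big) \leq C_2^T
\]
where $C_2$ depends only on $C$, $j$ and $k$.
\end{prop}

\begin{proof}
For a complex $\cG$ on $\A^N$, let $\cG_m$ be its restriction to the $m$-dimensional member of a general flag of affine subspaces. Let $b_m(\cG)$ be the sum of the compactly supported Betti numbers of $\cG_m$. Let $B_m(\cG)$ be the same sum for the perverse sheaf $\bigoplus_i {}^p\mathcal H^i(\cG_m)$, and let $\mathrm{eu}_m(\cG)$ be the Euler characteristic of that perverse sheaf.

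For $\mathcal P$ perverse on $\A^m$, Artin's theorem gives $H^a_c(\mathcal P) = 0$ for $a<0$. The dual of Deligne's weak Lefschetz theorem \cite[Corollary 3.4.1]{KatzACT} gives $\dim H^a_c(\mathcal P) \leq \dim H_c^{a-1}(\mathcal P|_{\A^{m-1}}[-1])$ for $a \geq 1$ and a general hyperplane. So the positive degrees contribute at most $B_{m-1}$ to $B_m$. Using the perverse spectral sequence for the first two inequalities, we get
\[
b_m \leq B_m \leq b_m + 2B_{m-1}, \qquad \mathrm{eu}_m \leq B_m \leq \mathrm{eu}_m + 2B_{m-1}.
\]
It follows that if $\mathrm{eu}_m(\cG) = \mathrm{eu}_m(\cG')$ for every $m$, then
\begin{equation} \label{Compare}
b_N(\cG) \leq (N+1)2^{N+1} \max_m b_m(\cG').
\end{equation}

By a theorem of Deligne \cite[\S 2]{Ill}, two sheaves on a proper variety have the same Euler characteristic if they are isomorphic on every strict henselization. Also, compactly supported Euler characteristics are unchanged by a rank one lisse twist of order prime to $p$. In the case $k=0$, the second fact and \eqref{Compare} let us remove $\cK$. We then apply \cite[Theorem 12]{KatzBetti}, which bounds the Betti numbers of $\cL_\psi(\Phi)$ on a variety cut out by $N'$ equations in $\A^N$ by $C_3^{N+N'}$, with $C_3$ depending only on the degrees.

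For general $k$, consider the sheaves $\cL = \cL_\chi(t-x)$, $\cK_0 = \bigotimes_\tau \cK_\tau(x)$, and $\cL' = \cL \otimes \cK_0^{-1}$ on the $x$-line. The last one is unramified at $\infty$. By \eqref{LocalE}, the middle extensions to $\PP^1$ of
\[
\cE_1 = \cE \oplus \cE \oplus \cK_0 \oplus \cK_0^{-1}, \qquad
\cE_2 = \cL \oplus \cL^{-1} \oplus \cL' \oplus \cL'^{-1} \oplus \overline{\mathbb Q}_\ell \oplus \overline{\mathbb Q}_\ell
\]
are isomorphic on every strict henselization. As $\cE^{(n)}$ is a summand of $\cE_1^{(n)}$, we may replace $\cE$ by $\cE_1$. Formation of perverse cohomology commutes with strict henselization. So Deligne's theorem, applied on the closure of $Y$ in $\PP^N \times (\operatorname{Sym}^n \PP^1)^k$, and \eqref{Compare} let us replace $\cE_1$ by $\cE_2$ and $Y$ by its linear sections.

The cohomology for $\cE_2$ is that of rank one sheaves on spaces of decompositions of each divisor into six parts. Stratify these spaces by the multiplicities of the parts at $\infty$. We get at most $(n+1)^{12k}$ strata, each parametrizing factorizations of every $f_r$ into a constant and six monic polynomials. We adjoin inverses of the values of these factors at the points where the corresponding sheaves ramify. Each stratum then falls under the case $k=0$.
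\end{proof}

The same adjunction of inverses shows that Proposition \ref{Betti} applies to all the sheaves below. By the Grothendieck--Lefschetz formula and \cite{Weil2}, if the cohomology of such a sheaf vanishes in degrees greater than $i$, then the sum of its trace function is $\lesssim q^{i/2}$.

\section{Vanishing of Cohomology}

In this section $\iota$ always denotes the inclusion of the open set where a function $z$ is nonzero. Call a sheaf on that open set \emph{clean} at a point with $z=0$ if its image under $R\iota_*$ has zero stalk there. This depends only on the restriction of the sheaf to the strict henselization at the point.

\begin{lem} \label{Translate}
Let $\rho \colon U \to S$ be a smooth morphism of varieties, let $z$ be a function on $S$, let $\cG$ be a sheaf on $S[1/z]$, and let $\Phi$ be a function on $U$. Suppose that $x \in U$ has $z(x) = 0$, and that the differential of $\Phi$ along the fiber of $\rho$ is nonzero at $x$. Then $\cF = \rho^*\cG \otimes \cL_\psi(\Phi/z^d)$ is clean at $x$.
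\end{lem}

\begin{proof}
The map $(\rho,\Phi)$ is smooth at $x$. By smooth base change we may assume that $U = S \times \A^1$ and that $\Phi$ is the last coordinate. Consider the smooth map $m \colon U \times \A^1 \to U$ that translates $\Phi$ by $z^d$ times the new coordinate. We have $m^*\cF \cong \cF \boxtimes \cL_\psi$, so $m^*R\iota_*\cF \cong R\iota_*\cF \boxtimes \cL_\psi$. On $\{x\} \times \A^1$ the left side is constant, while the right side is $(R\iota_*\cF)_x \otimes \cL_\psi$. Hence $(R\iota_*\cF)_x = 0$.
\end{proof}

Let $Y = Y^0 \times \A^M$ with $Y^0$ smooth, and give the coordinates of $\A^M$ positive weights less than $p$. For a sheaf $\cF$ on $Y$, let $\widehat\cF$ be its pullback to the locus $z \neq 0$ in $Y \times \A^1$ under $(\beta,w,z) \mapsto (\beta,z^{-1} \cdot w)$. For $\beta \in Y^0$, let $Z_\beta \subseteq \A^M$ be the closure of the set consisting of $0$ and of those $w$ for which $\widehat\cF$ is not clean at $(\beta,w,0)$.

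\begin{lem} \label{Artin}
We have $H^i_c(\{\beta\} \times \A^M, \cF) = 0$ for $i > \dim Y + \dim Z_\beta$. If $Z_\beta = \{0\}$ for every $\beta$, then the compactly supported pushforward of $\cF[\dim Y]$ to $Y^0$ is semiperverse.
\end{lem}

\begin{proof}
Compactify $\A^M$ by the weighted projective space in which $z$ has weight $1$. The slice $w_i = 1$ in $Y \times \A^1$ has a chart of this compactification as its quotient by a finite group. The product of the slice with $\mathbb G_m$ is \'etale over $Y \times \A^1$. So over $\beta$, the restriction of $R\iota_*\cF$ to the boundary is supported on the projectivization of $Z_\beta$.

The complex $\cF[\dim Y]$ is semiperverse. Semiperversity is preserved by restriction to closed subvarieties, and by pushforward along affine maps \cite[Th\'eor\`eme 4.1.1]{BBD}. So the ordinary pushforward of $\cF$ to $Y^0$ has stalks in degrees at most $\dim Y$, and the boundary over $\beta$ has cohomology in degrees at most $\dim Y + \dim Z_\beta - 1$. The excision triangle gives the first claim. In the second claim the boundary term vanishes, so the two pushforwards agree.
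\end{proof}

We apply this to the sheaf that comes from \eqref{Expansion}, namely
\[
\cF = \bigotimes_{r=1}^k \cE^{(n)}(f_r) \otimes \cL_\chi\big(yf_r(v_r^2-1)\big)^{-1} \otimes \cL_\psi \Big( -\sum_\tau \Res_\tau \frac{(\alpha+yv_r)f_r \, dt}{P^j} \Big),
\]
on one of two spaces.
\begin{itemize}
\item On $Y_1$, the jets $y, \alpha, v_1, \dots, v_k$ vary with prescribed reductions $y_0, \alpha_0, u_1, \dots, u_k$ modulo $P$, and the $f_r \in V_n$ vary subject to $f_r(\tau) \neq 0$ for all $\tau$.
\item On $Y_2$, we have $k=1$ and the jets $y,\alpha$ are fixed, while $v = v_1$ and $f = f_1$ vary subject to $\Delta(v(\tau))f(\tau) \neq 0$ for all $\tau$.
\end{itemize}
In a variable jet, the coefficient of $(t-\tau)^m$ is given weight $m$. We expand $f \in V_n$ as $\sum_{m=0}^d f^{[m]}P^m$ with $\deg f^{[m]} < T$, and give the coefficients of $f^{[m]}$ weight $m$. The coordinates of weight $0$ form $Y^0$.

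A point of $Y \times \A^1$ with $z \neq 0$ gives jets and polynomials through the map defining $\widehat\cF$. After substituting $t = \tau + zs$, their coefficients as polynomials in $s$ extend regularly to $z=0$. So a point with $z=0$ gives, for each $\tau$, polynomials in $s$ of degree at most $d$, which we call its \emph{local polynomials} and denote again by $y,\alpha,v_r,f_r$. For instance the local polynomial of $f$ is $\sum_m f^{[m]}(\tau)(P'(\tau)s)^m$. The local polynomials at all the $\tau$ determine the point. On $Y_2$ the local polynomials $y$ and $\alpha$ are constant.

\begin{lem} \label{Critical}
Suppose that $\widehat\cF$ is not clean at a point $x$ with $z = 0$. Fix $\tau$, divide the local polynomials $f_r$ by $c(\tau)$, and let $A_r$ be the polynomial of degree at most $d$ congruent to $1+(\alpha+yv_r)f_r$ modulo $s^{d+1}$. Then $f_r$ divides $A_r^2-1$ and $y(0)f_r(0) = b(v_r(0))$. On $Y_1$ the congruences \eqref{System} hold. On $Y_2$ we have $N((f,A);y,\alpha) \equiv 0 \bmod s^{d+1}$.
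\end{lem}

\begin{proof}
We first find a chart in which the roots of a local polynomial $f_r$, say of degree $m$, can be moved while all other zeros stay fixed.

The polynomials $\sum_i f^{[i]}(P/z)^i$, with coefficients in $\Fb[z]$, form the lattice $\Lambda$ of all $f \in \Fb[z^{\pm1}][t]$ of degree at most $n$ such that $f(\tau'+zs) \in \Fb[z,s]$ for every root $\tau'$ of $P$. Indeed, they lie in this lattice, and they form a saturated sublattice because passing to local polynomials is injective. Let $\Lambda'$ be the lattice of those $G$ of degree at most $n-m$ such that $G(\tau+zs)$, and $z^{-m}G(\tau'+zs)$ for every $\tau' \neq \tau$, lie in $\Fb[z,s]$. We view $\Lambda$ and $\Lambda'$ as vector bundles on the $z$-line. For $H$ monic of degree $m$, the formula
\[
f = H\Big(\frac{t-\tau}{z}\Big) G
\]
defines a morphism from the space of triples $(z,H,G)$ to $\Lambda$. At $z=0$ it multiplies the polynomial attached to $G$ at $\tau$ by $H$, and the one at $\tau' \neq \tau$ by $(\tau'-\tau)^m$.

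Let $H_0$ be the monic multiple of the local polynomial $f_r$ of $x$ at $\tau$. Multiplication by $H_0$ is injective on $\Lambda'/z$. Its image is contained in the subspace of $\Lambda/z$ where $H_0$ divides the local polynomial at $\tau$. That subspace has codimension $m$, so it equals the image. Hence $x$ lifts to a triple $(0,H_0,G_0)$, and the polynomial of $G_0$ at $\tau$ is a nonzero constant. If $G_0\dot H + H_0\dot G = 0$ with $\deg \dot H < m$, then $H_0$ divides $\dot H$, so $\dot H = 0$ and $\dot G = 0$. The dimensions agree, so the morphism is \'etale at this triple.

Near this triple, $H$ and $G$ have disjoint divisors when $z \neq 0$, so $\cE^{(n)}(f) = \cE^{(m)}(H) \otimes \cE^{(n-m)}(G)$. The divisor of $H$ specializes to $m[\tau]$ at $z=0$. By \eqref{LocalE}, on the strict henselization $\cE^{(m)}(H)$ is a sum of pushforwards from the finite covers $H = H_+H_-$, with $H_\pm$ monic. The sheaves pushed forward are $\mathcal M_\tau(H_+) \otimes \mathcal M_\tau(H_-)^{-1}$, up to a Kummer sheaf in $z$.

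We do this for every $r$. On one of the resulting covers, the sheaf is not clean at some point over $x$. Up to Kummer sheaves of units, which are lisse, it has the form in Lemma \ref{Translate}, where $S$ is the space of $(z,G_1,\dots,G_k)$. To see this, note that for a power series $\varphi$ in $s = (t-\tau')/z$ with regular coefficients, $z^d\Res_{\tau'} \varphi \, dt/P^j$ is regular, and equals $P'(\tau')^{-j}[s^d]\varphi$ at $z=0$.

At $z=0$, the terms of $\Phi$ with $\tau' \neq \tau$ do not involve the $H_{r,\pm}$ or the jets at $\tau$. With $f_r$ divided by $c(\tau)$, the term at $\tau$ is a nonzero constant times
\[
[s^d] \sum_{r=1}^k \Big( 2\log H_{r,-} + \log y + \log(v_r^2-1) + (\alpha+yv_r)f_r \Big).
\]
Here $f_r$ is a fixed constant times $H_{r,+}H_{r,-}$ along the fiber over $S$. By Lemma \ref{Translate}, all the partial derivatives of this expression vanish.

Varying $H_{r,\pm}$ gives $[s^d]\big((A_r \mp 1)\dot H/H_{r,\pm}\big) = 0$ whenever $\deg \dot H < \deg H_{r,\pm}$. The differential $(A_r \mp 1)\dot H \, ds/(s^{d+1}H_{r,\pm})$ is regular at infinity, so its residues at the roots of $H_{r,\pm}$ sum to zero for every such $\dot H$. Therefore $H_{r,\pm}$ divides $A_r \mp 1$, and $f_r$ divides $A_r^2-1$.

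Varying $v_r$ gives $2v_r + yf_r(v_r^2-1) \equiv 0$. This holds modulo $s^d$ on $Y_1$, and modulo $s^{d+1}$ on $Y_2$, where $v(0)$ varies too. Its constant term is $y(0)f_r(0) = b(v_r(0))$, and multiplying it by $yf_r$ gives $N((f_r,A_r);y,\alpha) \equiv 0$. On $Y_1$, varying $\alpha$ and $y$ gives $\sum_r f_r \equiv 0$ and $\sum_r (A_r - \alpha f_r) \equiv 0$ modulo $s^d$.
\end{proof}

These conditions are preserved by the substitution
\[
(f_r, A_r, y, \alpha) \mapsto \big(y(0)f_r, \ A_r - \alpha(0)f_r, \ y/y(0), \ (\alpha-\alpha(0))/y(0)\big).
\]
After it, $(f_r,A_r)$ lies in $\Theta_{v_r(0)}$ and $(y(0),\alpha(0)) = (1,0)$, so Section \ref{PolygonSection} applies.

\begin{cor} \label{Distinct}
Let $1 \leq k \leq 2K$, and let $u_1, \dots, u_k \in \cU$ be such that the $b(u_r)^2$ are distinct. Then
\[
\E \, \phi_{u_1} \cdots \phi_{u_k} \lesssim Q^{-k-1}.
\]
\end{cor}

\begin{proof}
It suffices to average over the $(y,\alpha)$ with a given reduction $(y_0,\alpha_0)$. By \eqref{Expansion}, this average is $\varepsilon^k Q^{-2d}q^{-kn/2}Q^{-kj/2}$ times the sum of the trace function of $\cF$ over $Y_1(\F_q)$. By Lemma \ref{Phase}, only the fiber over the point $\beta$ given by $y_0f_r \equiv cb(u_r) \bmod P$ contributes.

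By Lemma \ref{Critical}, a point of $Z_\beta$ gives for each $\tau$ a point of $Z(u_1(\tau), \dots, u_k(\tau))$. It is determined by these points together with the coefficients of $s^d$ in $y$ and $\alpha$, because $v_r$ can be recovered from $A_r$. Theorem \ref{Polygon} with $C = k+4$ gives $\dim Z_\beta \leq (2d-k-2)T$. Since $\dim Y_1 = (k+2)dT + k(n+1)$, Lemma \ref{Artin} and Proposition \ref{Betti} bound the average by
\[
\lesssim Q^{-2d}q^{-kn/2}Q^{-kj/2} \cdot Q^{(k+2)d/2} q^{k(n+1)/2} Q^{(2d-k-2)/2} = q^{k/2}Q^{-k-1}. \qedhere
\]
\end{proof}

\begin{cor} \label{SquareBound}
For every $(y,\alpha)$ we have $\sum_{u \in \cU} |\phi_u(y,\alpha)|^2 \lesssim 1$.
\end{cor}

\begin{proof}
We work on $Y_2$. At a point that is not clean, Lemmas \ref{Critical} and \ref{Contact} show that the local polynomials $f$ and $A$, and hence $v$, are constant for every $\tau$. So $Z_\beta = \{0\}$ for every $\beta$, and the compactly supported pushforward of $\cF[\dim Y_2]$ to $Y_2^0$ is semiperverse. The same holds for the sheaf $\cF'$ defined with $\overline\psi$ and $\overline\chi$.

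On a stratum of dimension $m$, the tensor product of two semiperverse complexes has stalks in degrees at most $-2m$. So its compactly supported cohomology vanishes in positive degrees. Thus $\cF \boxtimes \cF'$ on $Y_2 \times_{Y_2^0} Y_2$ has no compactly supported cohomology above degree $2\dim Y_2 = 2(jT+n+1)$. For each $u$ only one residue of $f$ modulo $P$ contributes to \eqref{Expansion}, so the sum of the trace function of this sheaf is $q^nQ^j\sum_{u \in \cU}|\phi_u(y,\alpha)|^2$. We conclude by Proposition \ref{Betti}.
\end{proof}

\section{Hecke Eigenvalues in Short Progressions}

In this section and the next we assume that $l \geq 0$. Put $m = n-dT = T-2-l$, so that $H = P^dV_m$ is the group of multiples of $P^d$ in $V_n$. Let $I = f_0+H$, with $\deg f_0 < dT$, range over the cosets of $H$ in $V_n$ that are prime to $P$. For $\xi \in \kappa$ put
\[
\widehat\lambda_I(\xi) = \frac{1}{|H|} \sum_{g \in V_m} \lambda(f_0+P^dg) \, e(\xi P^dg), \qquad
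e(\xi P^dg) = \psi \Big( \sum_\tau \frac{\xi(\tau)g(\tau)}{P'(\tau)} \Big).
\]
Every character of $H$ occurs for $q^{l+1}$ values of $\xi$, so $\sum_\xi |\widehat\lambda_I(\xi)|^2 \lesssim 1$.

\begin{prop} \label{Uniform}
With $\delta_0 = 1/(1000j^3)$, the average over $I$ of $\sum_{\xi \in \kappa} |\widehat\lambda_I(\xi)|^4$ is $\lesssim Q^{-\delta_0}$.
\end{prop}

Put $L = \lfloor T/(1000j^2) \rfloor$ and $\beta = c/f_0 \in \kappa^\times$. Let $\Sigma = \{-1+2i/d : 0 \leq i \leq d\} \subseteq \F_p$, a set with $j$ elements. We call $\xi$ \emph{resonant} for $I$ if there are $\epsilon_\tau \in \Sigma$, and an effective divisor $M$ on $\PP^1_{\Fb}$ of degree at most $L$, such that
\begin{equation} \label{Resonance}
\sum_\tau \frac{(\xi(\tau)+\epsilon_\tau\beta(\tau)) g(\tau)}{P'(\tau)} = 0 \quad \text{for all } g \in H^0(\cO(m)(-M)).
\end{equation}

\begin{lem} \label{Nonresonant}
If $\xi$ is not resonant for $I$, then $\widehat\lambda_I(\xi) \lesssim q^{-L/2j}$.
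\end{lem}

\begin{proof}
We apply Lemma \ref{Artin} to $Y = V_m$, with all weights equal to $1$. For $g_0 \neq 0$, let $M_0$ be the part of the divisor of $P^dg_0$ supported at the multiple zeros of $g_0$ and at the common zeros of $g_0$ and $P$. A zero of multiplicity $i$ at a root of $P$ imposes $i$ conditions and contributes $d+i \leq ji$ to $\deg M_0$. A zero of multiplicity $i \geq 2$ elsewhere imposes $i-1$ conditions and contributes $i$. So the locus $\deg M_0 > L$ has codimension at least $L/j$, and it suffices to prove cleanness at $g_0$ when $\deg M_0 \leq L$.

We may pass to the cover $z = \zeta^d$, and we put $f = \zeta^df_0+P^dg$. The space of triples $(g,\zeta,M)$, with $M$ a subdivisor of degree $\deg M_0$ of the divisor of $f$, is \'etale over the $(g,\zeta)$-space at $(g_0,0,M_0)$. It maps smoothly to the space $S$ of triples $(\zeta,M,g|_M)$ with $f|_M = 0$. The fiber through our point is $g_0+H^0(\cO(m)(-M_0))$.

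For each $\tau$ with $g_0(\tau) \neq 0$, the polynomial $f$ has $d$ roots of the form $\tau+\zeta s$. At $\zeta = 0$ the values of $s$ are the simple roots of $f_0(\tau)+P'(\tau)^dg(\tau)s^d$, so \'etale locally they are invertible regular functions. By \eqref{LocalE}, such a root contributes the sum of two rank one sheaves. Their phases are $\pm\zeta^{-d}$ times a regular function whose value at $\zeta=0$ is
\[
-\frac{c(\tau)}{d \, s^d P'(\tau)^{j}} = \frac{\beta(\tau)g(\tau)}{d \, P'(\tau)}.
\]
The other zeros of $f$ outside $M$ are simple and stay away from $P$, so they contribute lisse sheaves.

Our sheaf is therefore a sum of sheaves as in Lemma \ref{Translate}, with $\zeta$ in place of $z$. Along the fiber, the differential of each phase is a linear form of the shape appearing in \eqref{Resonance}. None of these forms vanishes, so the sheaf is clean.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Uniform}]
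The nonresonant $\xi$ contribute $\lesssim q^{-L/j}$, by Lemma \ref{Nonresonant}. It remains to bound the average over $I$ of the sum of $|\widehat\lambda_I(\xi)|^2$ over resonant $\xi$.

Suppose that \eqref{Resonance} holds, and let $M_1$ be the monic polynomial defining the finite part of $M$. Let $U$ be the polynomial of degree less than $T$ with $U(\tau) = (\xi(\tau)+\epsilon_\tau\beta(\tau))M_1(\tau)$. By the residue theorem, \eqref{Resonance} says that $\deg U \leq l+\deg M \leq 2L$. So $\rho = U/M_1$ is a rational function of degree at most $2L$, and
\[
\xi(\tau)+\epsilon_\tau\beta(\tau) = \rho(\tau) \quad \text{for } \tau \notin M.
\]
Two distinct rational functions of degree at most $2L$ agree at no more than $4L$ points. Call $\epsilon \in \Sigma$ \emph{frequent} if it equals $\epsilon_\tau$ for at least $T/4j$ roots $\tau \notin M$.

If $\epsilon$ is frequent, every Galois conjugate of $\rho$ agrees with $\xi+\epsilon\beta \in \kappa$ at $T/4j$ or more roots. There cannot be $8j$ distinct conjugates, since their agreement sets would cover at least $2T-128j^2L > T$ roots. So $\rho$ is defined over an extension of $\F_q$ of degree less than $8j$. An element of $\kappa$ is determined by its value at one root. Hence $\xi+\epsilon\beta$ lies in a set, independent of $I$, of size at most $8jTq^{8j(4L+2)} \lesssim Q^{1/4}$.

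If two values of $\epsilon$ are frequent, subtraction confines $\beta$ to a set of size $\lesssim Q^{1/2}$. The cosets $I$ with such $\beta$ contribute $\lesssim Q^{-1/2}$ to our average.

For all other $I$, a single $\epsilon$ occurs at more than $3T/4-L$ roots. Then $\rho$ agrees with its Frobenius conjugate at more than $4L$ points, so $\rho \in \F_q(t)$ and $\xi = \rho-\epsilon\beta$. There are at most $jq^{4L+2}$ pairs $(\rho,\epsilon)$. Fix one, and lift $\epsilon$ to an integer. Since $\chi(f_0+P^dg) = \chi(f_0)e(\beta P^dg)$, orthogonality of the characters $\omega$ modulo $P^d$ gives
\[
|H|^2 \sum_I |\widehat\lambda_I(\rho-\epsilon c/f_0)|^2 = \frac{1}{Q^{d-1}(Q-1)} \sum_\omega \Big| \sum_{f \in V_n} \lambda(f) \omega(f) \chi(f)^{-\epsilon} e(\rho f) \Big|^2.
\]
By the residue theorem, $e(\rho f)$ depends only on the restriction of $f$ to the polar divisor of $\rho$. So the right side is $\lesssim q^{n+4L}$ by Lemma \ref{RH}(2). All the pairs together contribute $\lesssim q^{8L}Q^{-1} \leq Q^{-1/2}$ to our average.
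\end{proof}

\section{Concentration of the Square Function}

The reduction below, by Parseval's identity in $\alpha$ and nonstationary phase in $y$, to Fourier uniformity of Hecke eigenvalues on short ranges, has an archimedean counterpart in \cite{Zhu}.

\begin{prop} \label{Concentration}
We have
\[
\E \sum_{u \in \cU} |\phi_u|^4 \lesssim Q^{-\delta_0}, \qquad \E \Big( \sum_{u \in \cU} |\phi_u|^2 - \sigma_n^2 \Big)^2 \lesssim Q^{-\delta_0}.
\]
\end{prop}

\begin{proof}
By \eqref{Expansion}, $|\phi_u|^2 = q^{-n}\sum_h \Lambda_u(y,h)e(-\alpha h)$, where $h$ runs over the multiples of $P$ in $V_n$ and
\[
\Lambda_u(y,h) = \sum_{f \in V_n} \lambda(f)\lambda(f+h) W_u(y(f+h)) \overline{W_u(yf)}.
\]
The terms for different $h$ are orthogonal as functions of $\alpha$.

The term $h=0$ contributes $\lesssim Q^{-1}$ to the first average. For all but $O(1)$ residues $w$ modulo $P$, the number of $u \in \cU$ with $cb(u) = w$ is $1+\big(\frac{c^2+w^2}{P}\big)$. By Hasse's bound, the mean over $y$ of $\big(\frac{(c^2+y^2f^2)(c^2+y^2f_1^2)}{P}\big)$ is $O(Q^{-1/2})$ for units $f \not\equiv \pm f_1$. So the mean square of $q^{-n}\sum_u \Lambda_u(y,0) - \sigma_n^2$ is $\lesssim Q^{-1/2}$.

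For $1 \leq \nu \leq d$, put
\[
D_\nu = \sum_{\substack{h \in V_n \\ P^\nu \mid h}} \ \sum_{x \bmod P^{j-\nu}} |C_\nu(x,h)|^2, \qquad
C_\nu(x,h) = \sum_{\substack{f \in V_n \\ f \equiv x \bmod P^{j-\nu}}} \lambda(f)\lambda(f+h).
\]
We claim that, summing over the $h$ that are exactly divisible by $P^\nu$,
\begin{equation} \label{Sieve}
\sum_h \E \sum_{u \in \cU} |\Lambda_u(y,h)|^2 \ll D_\nu, \qquad \sum_h \E \Big| \sum_{u \in \cU} \Lambda_u(y,h) \Big|^2 \ll D_\nu.
\end{equation}

Suppose first that $\nu < d$. A polynomial $G$ with unit derivative maps a residue class modulo $P$ bijectively onto a residue class. So the mean of $e(xG(y))$ on such a class vanishes unless $P^d \mid x$. By Lemma \ref{Phase}, $\Psi_u(y(f+h)) - \Psi_u(yf)$ is $h$ times a polynomial in $y$ whose derivative is $-b(u)/a(u)$ modulo $P$. Hence $\Lambda_u$ is orthogonal to $\Lambda_{u'}$ unless $u' = u^{\pm1}$, and it suffices to prove the first bound.

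Fix $u$ and a class of $y$ modulo $P$. This fixes the residue $x_0$ of $f$ modulo $P$. When we expand $|\Lambda_u|^2$, the phase of the pair $(f,f_1)$ is $h(f-f_1)G(y)$. By Lemma \ref{Phase}, $G \equiv c/(a(u)x_0^2) \bmod P$ and $G'$ is a unit. So only pairs with $f \equiv f_1 \bmod P^{d-\nu}$ survive, and the mean of $|\Lambda_u|^2$ on the class is
\[
\sum_{\substack{f \equiv x_0 \bmod P \\ f_1 \equiv f \bmod P^{d-\nu}}} \lambda(f)\lambda(f+h)\lambda(f_1)\lambda(f_1+h) \, e\big(\rho h(f-f_1)\big), \qquad \rho = \frac{c}{a(u)x_0^2}.
\]
This is nonnegative for every $\rho \in \kappa$, being a sum of squared absolute values. For given $x_0$, each $\rho$ comes from at most two $u$. Summing over all $\rho$ gives a factor $Q$ and forces $f \equiv f_1 \bmod P^{j-\nu}$. Each class of $y$ has measure $1/(Q-1)$, so \eqref{Sieve} follows.

Now let $\nu = d$. Then $\Lambda_u(y,h) = C_d(x,h)e(-ca(u)h/x)$ with $x = cb(u)/y$, which gives the first bound. For the second, put $\Gamma(x,\xi) = \sum_{h \neq 0} C_d(x,h)e(-\xi h)$ on $\kappa^\times \times \kappa$. Then $\sum \Gamma = 0$ and $\sum |\Gamma|^2 \leq QD_d$. By Parseval's identity, we must bound the mean square over $(y,\alpha) \in \kappa^\times \times \kappa$ of
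\[
\sum_{u \in \cU} \Gamma \Big( \frac{cb(u)}{y}, \ \alpha+\frac{ya(u)}{b(u)} \Big).
\]
A single term has mean square $\ll D_d/Q$, so we may extend the sum to all $u \in \kappa \setminus \{0,\pm1\}$. It becomes the sum of $\Gamma$ over the curve $(\xi-\alpha)^2 - c^2/x^2 = y^2$.

The map $(x,\xi) \mapsto (\xi, \xi^2-c^2/x^2)$ to $\kappa^2$ is at most two-to-one. Our curves are preimages of lines, and each line occurs for at most two pairs $(y,\alpha)$. Two points of $\kappa^2$ lie on exactly one line. So for a function on $\kappa^2$ with sum zero, the squared absolute values of its line sums add up to $Q$ times its squared norm. The mean square is thus $\ll Q^{-1}\sum|\Gamma|^2 \leq D_d$, which proves \eqref{Sieve}.

It remains to show that $q^{-2n}D_\nu \lesssim Q^{-\delta_0}$. For every $h_0$, Parseval's identity on $H$ gives
\[
\sum_{h \in h_0+H} \Big| \sum_{f \in I} \lambda(f)\lambda(f+h) \Big|^2 \leq |H|^3 \sum_{\xi \in \kappa} |\widehat\lambda_I(\xi)|^2 |\widehat\lambda_{I+h_0}(\xi)|^2.
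\]
A class modulo $P^{j-\nu}$ consists of $Q^{\nu-1}$ cosets of $H$, and $h$ runs over $Q^{d-\nu}$ cosets. So the Cauchy--Schwarz inequality and Proposition \ref{Uniform} give
\[
D_\nu \leq Q^{d-1}|H|^3 \sum_I \sum_\xi |\widehat\lambda_I(\xi)|^4 \lesssim Q^{2d-1}|H|^3Q^{-\delta_0}.
\]
As $|H|Q^d = q^{n+1}$ and $|H| \leq Q$, this is the required bound.
\end{proof}

\section{Proof of Theorem \ref{Main}}

We begin by removing the restrictions on $u$ and on the coset in Corollary \ref{SquareBound}. We claim that for every $l \geq -1$,
\begin{equation} \label{AllLabels}
\sum_{u} |\phi_u(g_l\bk)|^2 \lesssim 1, \qquad \bk \in \GL_2(\cO_P).
\end{equation}

Let $l \in \{0,1\}$. For $x \in \F_q$ put $\gamma_x = \smat{0}{-1}{1}{x}$. Left invariance under $\gamma_x$ gives $\phi_u(g_l\bk) = \phi_u(g_{-l}\gamma_x\bk)$, where $\gamma_x\bk$ is placed at $P$. The bottom rows $(r_1,r_2)$ of the matrices $\gamma_x\bk$ reduce to $q$ distinct points of $\PP^1(\kappa)$. For all but two $x$ we can write $\gamma_x\bk \equiv \bk(y,\alpha)\diag(r_1,r_2) \bmod P^j$. The diagonal factor takes $\phi_u$ to $\phi_{u'}$, where $\varrho(u') = \varrho(u)r_2/r_1$. If $q > \deg\Delta+3$, then for each $u$ some $x$ gives $u' \in \cU$. So \eqref{AllLabels} follows from Corollary \ref{SquareBound} applied with $-l$. This also covers $g_{-1}$, which lies in $\cX_1$.

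For $l \geq 1$, the $q+1$ Hecke neighbors at $\infty$ of a point of $\cX_l$ consist of one point of $\cX_{l+1}$ and $q$ points of $\cX_{l-1}$. All the $\phi_u$ are eigenfunctions of this Hecke operator, with a common eigenvalue of absolute value at most $2\sqrt q$. The triangle inequality now gives \eqref{AllLabels} by induction on $l$.

Partition $\cU$ into the classes $\{\pm u^{\pm1}\}$, which are the fibers of $b(u)^2$. For a class $\mathfrak c$ put $X_{\mathfrak c} = \sum_{u \in \mathfrak c} \phi_u$, which is real by \eqref{Conj}. Let $p_i = \sum_{\mathfrak c} X_{\mathfrak c}^i$, and let $e_k$ be the $k$th elementary symmetric polynomial in the $X_{\mathfrak c}$. Corollaries \ref{Distinct} and \ref{SquareBound} give
\[
\E \, e_k \lesssim Q^{-1} \quad (1 \leq k \leq 2K), \qquad |p_i| \leq p_2^{i/2} \lesssim 1 \quad (2 \leq i \leq 2K).
\]
Newton's identities can be written as a sum over the partitions $\mathcal S$ of $\{1,\dots,k\}$:
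\begin{equation} \label{Newton}
k! \, e_k = \sum_{\mathcal S} \prod_{S \in \mathcal S} (-1)^{|S|-1}(|S|-1)! \, p_{|S|}.
\end{equation}
Every term other than $p_1^k$ has degree at most $k-2$ in $p_1$. So by induction, $\E p_1^k \lesssim 1$ for even $k \leq 2K$.

The difference $\phi-p_1$ is a sum of $O(1)$ packets. By \eqref{AllLabels} it is $\lesssim 1$ pointwise, and by Lemma \ref{Whittaker} its mean square is $\lesssim Q^{-1}$. In particular $\E\phi^{2K} \lesssim 1$, for every $l \geq -1$. Arguing with the $\gamma_x$ and the Hecke relation as above, now for the $L^{2K}$-norm in $\bk$, we see that the mean of $\phi^{2K}$ on all of $\cX_l$ is $\lesssim 1$.

From now on let $l \geq 0$ and $k \leq K$. The cosets omitted by $\E$ have proportion $2/(Q+1)$, so the Cauchy--Schwarz inequality gives
\begin{equation} \label{Replace}
\frac{1}{\mu(\cX_l)}\int_{\cX_l} \phi^k \, d\mu - \E p_1^k \lesssim Q^{-1/2}.
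\end{equation}

Next we estimate the higher power sums. Proposition \ref{Concentration} gives $\E p_4 \lesssim Q^{-\delta_0}$. Since $p_i^2 \leq p_4p_2^{i-2}$, we get $\E p_i^2 \lesssim Q^{-\delta_0}$ for $3 \leq i \leq K$. By \eqref{Conj},
\[
p_2 = \sum_{u \in \cU} |\phi_u|^2 + \sum_{u \in \cU} \phi_u^2 + \sum_{u \in \cU} \phi_u\phi_{-u} + \sum_{u \in \cU} \phi_u\phi_{-1/u}.
\]
By \eqref{Expansion} and Lemma \ref{Phase}, replacing $(y,\alpha)$ by $(y+P^dyx_1, \alpha+P^dyx_2)$ multiplies $\phi_u$ by the character $e(-cP^d(a(u)x_1+b(u)x_2))$. The terms of the last three sums thus have frequencies $2(a(u),b(u))$, $(2a(u),0)$, and $(0,2b(u))$. Within each sum a frequency occurs at most twice, so its mean square is $\ll \E\sum_{u \in \cU}|\phi_u|^4$. Proposition \ref{Concentration} and Lemma \ref{RH}(1) now give $\E(p_2-\sigma^2)^2 \lesssim Q^{-\delta_0}$.

By the Cauchy--Schwarz inequality, we may therefore replace $p_2$ by $\sigma^2$, and $p_i$ by $0$ for $i \geq 3$, in the average of \eqref{Newton}, at a cost of $\lesssim Q^{-\delta_0/2}$. The right side of \eqref{Newton} becomes $\sigma^k \mathrm{He}_k(p_1/\sigma)$, where $\mathrm{He}_k$ is the monic Hermite polynomial for the standard Gaussian. Hence
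\[
\E \, \mathrm{He}_k(p_1/\sigma) \lesssim Q^{-\delta_0/2}, \qquad 1 \leq k \leq K.
\]
The polynomial $x^k-m_k$ is a linear combination of $\mathrm{He}_1, \dots, \mathrm{He}_k$, so $\E(p_1/\sigma)^k - m_k \lesssim Q^{-\delta_0/2}$.

We combine this with \eqref{Replace}, and use Lemma \ref{Whittaker} to restore the normalization $\int\phi^2d\mu = 1$. This gives the formula in Theorem \ref{Main} with an error of at most $C'C^TQ^{-\delta_0/2}$, where $C$ depends only on $j$ and $K$. Enlarging $p_0$ so that $C \leq p_0^{\delta_0/4}$, we obtain the theorem with $\delta = \delta_0/4$. \qed

\section{Proof of Corollary \ref{Dist}}

The normal law is determined by its moments and has a continuous distribution function. So there are $K$ and $\eta > 0$ such that a probability measure whose first $K$ moments are within $\eta$ of $m_1, \dots, m_K$ has a distribution function within $\epsilon/2$ of the normal one. Take $j_0$ and $p_0$ from Theorem \ref{Main} for this $K$.

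Finitely many of the sets $\cX_l$ have total measure greater than $1-\epsilon/2$. Once $\deg P$ is large enough, Theorem \ref{Main} shows that the distribution function of $\phi$ on each of them is within $\epsilon/2$ of the normal one. The distribution of $\phi$ on $\cX$ is the average of its distributions on the $\cX_l$, weighted by $\mu(\cX_l)$, so the corollary follows. \qed

\end{document}
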